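\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\title{Faster Algorithms for Maximum $k$-Coverage and\\ Partial $k$-Dominating Set via Folding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Maximum $k$-Coverage asks how many elements of a size-$u$ universe can be covered by $k$ out of $n$ given sets. Let $s$ be the maximum set size, $f$ the maximum frequency, and $N_h=\min\{n,fu^{1/h},fs^{1/(h-1)}\}$. Fischer, K\"unnemann and Redzic solved the problem in time roughly $(N_2^{\omega/3}+N_3)^k$ and proved this optimal under the clique and hyperclique hypotheses. With the recent bound $\omega\le 9/4$, they solve Partial $k$-Dominating Set with optimum $t$ in time $O(nt+t^{1.5k+O(1)})$, and they beat exhaustive search only for $t<n^{2/3}$.

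We improve both terms. Up to lower-order factors, we solve Maximum $k$-Coverage in time
\[
(N_2^{0.7484}+N_3^{0.975}+N_4)^k
\qquad\text{and in time}\qquad
(N_2^{1-\eps_h}+N_{h+1})^k\quad\text{for every }h\ge2,
\]
where $\eps_h=2^{-O(\log^2h)}$. For large $k$ this is polynomially faster whenever $u$ and $s$ are positive powers of $n$ and $f\le n^{1-\Omega(1)}$. The condition on $f$ is necessary under the $k$-OV hypothesis. For Partial $k$-Dominating Set we obtain time $O(nt+t^{1.497k+O(1)})$, and we beat exhaustive search for all $t\le n^{1-\Omega(1)}$.

Our main tool is to \emph{fold} a sum along an error-correcting code. It also improves the savings in the recent algorithms for $h$-uniform hypercliques from doubly exponentially small to quasi-polynomially small in $h$.
\end{abstract}

\section{Introduction}

Suppose that a city can afford $k$ sensors, and that each of $n$ possible sites would monitor a known set of streets. How many streets can be monitored? This is the \emph{Maximum $k$-Coverage} problem (\emph{Max $k$-Cover}): given $S_1,\dots,S_n\subseteq[u]$, compute the maximum of $|S_{x_1}\cup\dots\cup S_{x_k}|$. If the sets are the closed neighborhoods of a graph, we obtain \emph{Partial $k$-Dominating Set}, whose optimum we denote by $t$. For general instances, the best known algorithms essentially try all $n^k$ choices~\cite{EG04}.

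Fischer, K\"unnemann and Redzic~\cite{FKR26} showed that much can be gained if every set has size at most $s$ and every element lies in at most $f\le n$ sets. Write
\[
N_h=\min\{n,\ fu^{1/h},\ fs^{1/(h-1)}\},\qquad\text{so that } n\ge N_2\ge N_3\ge\dots\ge f .
\]
Their main theorem solves Max $k$-Cover in linear time plus
\begin{equation}\label{eq:old}
(N_2^{\omega/3}+N_3)^k\cdot(sf)^{O(1)},
\end{equation}
where $\omega$ is the matrix multiplication exponent. They matched the first term by a lower bound from the $k$-clique hypothesis, and the second by one from the 3-uniform hyperclique hypothesis.

Two things have happened since. First, $\omega\le9/4$ was proved~\cite{OAI26}, which turns \eqref{eq:old} into $t^{1.5k+O(1)}$ for Partial $k$-Dominating Set. Second, the hyperclique hypothesis was refuted~\cite{Fis26,ALPPW26,CIMY26}. This removes one of the lower bounds, but it does not supply a faster algorithm, because the reductions of~\cite{FKR26} go from hypercliques to coverage. It also leaves the clique term untouched. So we ask:

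\begin{center}
\textbf{Question 1:} Can Partial $k$-Dominating Set be solved faster than $t^{3k/2}$?\\
For which $t$ is exhaustive search really necessary?
\end{center}
\begin{center}
\textbf{Question 2:} For which $n,u,s,f$ can the bound \eqref{eq:old} be improved?
\end{center}

\subsection{Our Results}

Throughout, $k$ is a constant, and constants hidden in exponents do not depend on $k$. All our algorithms are deterministic.

\paragraph{Question 1: Partial $k$-Dominating Set.}
We go below the exponent $3/2$, and we move the threshold for beating exhaustive search from $t=n^{2/3}$ to $t=n^{1-o(1)}$.

\begin{theorem}[Partial $k$-Dominating Set]\label{thm:pds}
Partial $k$-Dominating Set can be solved in time $O(nt+t^{1.497k+O(1)})$. Moreover, for every $0<\delta<1$ there is $\eps=2^{-O(\log^2(2/\delta))}$ such that, for all sufficiently large $k$, instances with $t\le n^{1-\delta}$ can be solved in time $O(n^{(1-\eps)k})$.
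\end{theorem}

The new threshold is optimal under the $k$-Orthogonal Vectors ($k$-OV) hypothesis, which to our knowledge has not been refuted. Indeed, by~\cite[Theorems 4.1 and 4.2]{FKR26}, this hypothesis rules out time $t^{(1-\eps)k}$ for Partial $k$-Dominating Set and time $f^{(1-\eps)k}$ for Max $k$-Cover, for every $\eps>0$.

\paragraph{Question 2: Max $k$-Cover.}
Theorem~\ref{thm:pds} is a special case of our main result.

\begin{theorem}[Max $k$-Cover]\label{thm:main}
Max $k$-Cover can be solved in linear time plus either of the following:
\begin{enumerate}[label=(\alph*)]
\item $(N_2^{0.7484}+N_3^{0.975}+N_4)^k\cdot(sf)^{O(\sqrt k)}$;
\item $(N_2^{1-\eps_h}+N_{h+1})^k\cdot(sf)^{O_h(\sqrt k)}$ for any constant $h\ge2$, where $\eps_h=2^{-O(\log^2h)}$.
\end{enumerate}
\end{theorem}

Our lower-order factor is larger than the one in \eqref{eq:old}, so the improvement concerns large $k$. It then applies to the whole range not excluded by the $k$-OV hypothesis.

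\begin{corollary}\label{cor:all}
Let $u=n^\upsilon$, $s=n^\sigma$ and $f=n^\varphi$ for constants $\upsilon,\sigma>0$ and $0\le\varphi<1$. There is $\eps>0$ such that, for all sufficiently large $k$, Max $k$-Cover can be solved in time $O\big((N_2^{3/4}+N_3)^{(1-\eps)k}\big)$.
\end{corollary}

\paragraph{Beyond our Main Questions.}
By the reductions of~\cite{FKR26}, improving the two terms of \eqref{eq:old} requires faster algorithms for cliques and hypercliques. We prove the bounds that we need.

\begin{theorem}\label{thm:cliques}
The $k$-cliques of an $n$-vertex $h$-uniform hypergraph can be counted in time $n^{0.7482k+O(1)}$ for $h=2$, in time $n^{0.9525k+O(1)}$ for $h=3$, and in time $n^{(1-\eps_h)k+O_h(1)}$ for every $h$, where $\eps_h=2^{-O(\log^2h)}$.
\end{theorem}

For general $h$, the savings of Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26} are $2^{-\Theta(2^h)}$. For $h=3$, Fischer~\cite{Fis26} reports time $O(n^{3.9583})$ for $k=4$, which gives about $n^{0.99k}$ for large $k$. For $h=2$, the classical algorithm~\cite{NP85} now takes time $n^{0.75k+O(1)}$. A manuscript titled \emph{The $k$-Clique hypothesis is dead, for good} is cited in~\cite{JMN26}. We have not seen it, and we claim no priority for the case $h=2$.

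\paragraph{What remains open.}
The ideal answer to Question 1 would be time $t^{k+o(k)}$, matching the $k$-OV lower bound. We neither prove nor rule out this bound. By~\cite[Theorem 4.2]{FKR26} and its reduction, it would give $k$-clique detection in time $n^{k/2+o(k)}$. Conversely, our proof of Theorem~\ref{thm:main}(b) shows that it would follow if Theorem~\ref{thm:sp} below held with $\eta=1/2$ for every arity.

\subsection{Technical Overview}

\paragraph{From coverage to bounded arity.}
The algorithm of~\cite{FKR26} truncates inclusion--exclusion after the pairwise terms. This is sound because the truncation never overestimates the coverage. Truncating after the triples does overestimate it, so a hyperclique algorithm cannot simply be substituted.

Instead, we compute a generating function of the coverage exactly, using a Mayer-type cluster expansion. Each term comes with a hypergraph on the $k$ positions of a solution, and only tuples whose sets intersect along all its edges contribute. Building on the \emph{bundles} of~\cite{FKR26}, we show that positions tied together by large edges are cheap to guess. The remaining positions form a sum of products of bounded arity.

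\paragraph{Folding.}
The hyperclique algorithms of~\cite{Fis26,ALPPW26} rest on a swap identity. It splits a sum into a part of about half the size and a part in which some factors read two indices in swapped order. The two parts are then evaluated in different ways. As explained in~\cite{Fis26}, related ideas underlie the refutations of the Exponential Time Hypothesis.

We apply many swaps at once, indexed by the words of a linear code of dimension $\rho$. This gives one \emph{folded} term, which is $2^\rho$ times smaller, and fewer than $2^\rho$ \emph{twisted} terms. We arrange that in a twisted term every swapped bit becomes invisible to some factors. Since the code has few light words, all twisted terms together are cheap.

For large arity we use a single twist to merge all factors in pairs. The recursion then has depth $\log h$ rather than $h$, and this is the source of the quasi-polynomial savings.

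\section{Preliminaries}

Logarithms have base 2. A solution of Max $k$-Cover may repeat sets, which does not affect the optimum.

\paragraph{Matrix multiplication.}
Let $\omega(x,y,z)$ be the exponent of multiplying an $N^x\times N^y$ matrix by an $N^y\times N^z$ matrix in characteristic zero. This function is symmetric, homogeneous and convex. We use $\omega(1,1,1)\le9/4$~\cite{OAI26} and two bounds of Uzna\'nski~\cite[Corollary 1.2]{Uzn26}: $\omega(1,\frac12,1)=2$, and $\omega(1,r,1)\le1+r+\frac1{4r}$ for $r\ge1$. Convexity and cutting matrices into blocks give
\begin{align}
\omega(x,y,x)&\le x+y+x^2/(4y)&&\text{if }y\ge x,\label{eq:mm1}\\
\omega(x,y,z)&=x+z&&\text{if }2y\le\min\{x,z\},\label{eq:mm2}\\
\omega(x,y,x)&\le\max\{2x,\ \tfrac74x+\tfrac12y,\ \tfrac54x+y\},\label{eq:mm3}\\
\omega(x,y,x)&\le\max\{2x+\tfrac14y,\ \tfrac54x+y\}.\label{eq:mm4}
\end{align}
A product \emph{of shape} $(x,y,z)$ has dimensions $2^x\times2^y\times2^z$. Over the integers it takes time $2^{\omega(x,y,z)+o(x+y+z)}$ times a polynomial in the bit length of the entries.

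\paragraph{Sum-products.}
A \emph{sum-product} consists of a constant number of variables with finite domains and a constant number of integer-valued \emph{factors}. Its \emph{value} is the sum, over all assignments, of the product of the factors. It has \emph{arity} $h$ if every factor depends on at most $h$ variables.

By adding dummy values on which a unary factor vanishes, we assume that the $i$-th variable ranges over $\{0,1\}^{m_i}$ with $m_i\ge1$. We call $m=\sum_im_i$ the \emph{mass} and $\beta=\max_im_i$ the \emph{granularity}. If a factor can be evaluated in time $\tau$, then $O^*$ hides a factor $(m\tau)^{O(1)}$ and a constant depending on the number of variables and factors. Since $m/\beta$ is bounded by a constant, a term $o(m)$ in an exponent is absorbed by $O(\beta)$.

We often distribute the variables into \emph{blocks} whose sizes are prescribed constant fractions of $m$. Filling the blocks greedily exceeds each size by at most $\beta$ bits. We may also add unused one-bit variables, which multiplies the value by a known power of two. Hence, after increasing $m$ by $O(\beta)$, we can assume that all prescribed sizes are integers and are met exactly.

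\section{Algorithms for Max $k$-Cover and Partial $k$-Dominating Set}

In this section we derive our results from the following theorem, which is proved in Section~\ref{sec:fold}.

\begin{theorem}[Sum-Product Algorithms]\label{thm:sp}
A sum-product of mass $m$ and granularity $\beta$ can be evaluated in time $O^*(2^{\eta m+O(\beta)})$, where
\begin{enumerate}[label=(\roman*)]
\item $\eta=0.7482$ for arity $2$,
\item $\eta=0.9525$ for arity $3$,
\item $\eta=1-\eps_h$ for arity $h$, with $\eps_h=2^{-O(\log^2h)}\le 1/h$. Here the hidden constants may depend on $h$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cliques} follows at once: take $k$ variables ranging over the vertices, and one factor for every $h$ of them.

\subsection{Regularization}

The first step combines the exchange argument and the Regularization Lemma of~\cite{FKR26}. We include the short proof.

\begin{lemma}[Regularization]\label{lem:reg}
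After linear-time preprocessing, an instance of Max $k$-Cover reduces to $O(f^j)$ instances with budget $k-j$, for each $0\le j\le k$, at cost $(sf)^{O(1)}$ per instance. Each nontrivial instance has frequency at most $f$ and consists of $n'$ sets of size at most $s'\le s$, where
\[
n'=O(N_2)\qquad\text{and}\qquad N_h':=\min\{n',\ f(s')^{1/(h-1)}\}=O(N_h)\quad\text{for all }h\ge2 .
\]
\end{lemma}

\begin{proof}
It suffices to keep the $kfs$ largest sets. Indeed, any $k-1$ sets intersect at most $(k-1)sf$ sets. So a discarded set in a solution can be replaced by a kept set that is disjoint from the other $k-1$. After this step the instance has size $(sf)^{O(1)}$.

We continue recursively. Let $k$ be the current budget and $s'$ the current maximum set size; the instance is trivial if either is zero. Call a set \emph{heavy} if it has size at least $s'/k$. The optimum is at least $s'$, so every optimal solution contains a heavy set. If there are fewer than $2k^2f$ heavy sets, we branch on one of them, delete its elements and decrease the budget.

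Otherwise, let $T$ be the union of any $k-1$ sets. Its intersections with the heavy sets have total size at most $ks'f$. So some heavy set has at most $s'/(2k)$ elements in $T$, and hence at least $s'/(2k)$ elements outside $T$. Thus no optimal solution uses a set of size less than $s'/(2k)$, and we discard these sets. At most $2kuf/s'$ sets remain, and we keep the $kfs'$ largest of them.

Now $n'=O(\min\{n,fs',fu/s'\})$. The claimed bounds follow because a minimum is at most a weighted geometric mean, and
$(fu/s')^{1/h}\big(f(s')^{1/(h-1)}\big)^{(h-1)/h}=fu^{1/h}$.
\end{proof}

\subsection{Cluster Expansion and Bundles}

Fix a regularized instance, and write $k$ for its budget. Let $Z=(n')^k+1$ and
\[
\Sigma=\sum_{x\in[n']^k}Z^{|S_{x_1}\cup\dots\cup S_{x_k}|}.
\]
The optimum equals $\lfloor\log_Z\Sigma\rfloor$. For nonempty $e\subseteq[k]$, let $I_e(x)=|\bigcap_{i\in e}S_{x_i}|$ and $w_e(x)=Z^{(-1)^{|e|+1}I_e(x)}$. By inclusion--exclusion, the summand of $\Sigma$ is $\prod_ew_e(x)$. Writing $w_e=1+(w_e-1)$ for all $|e|\ge3$ and expanding, we get
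\begin{equation}\label{eq:mayer}
\Sigma=\sum_{\E}\Sigma_\E,\qquad\text{where}\quad
\Sigma_\E=\sum_{x}\ \prod_{|e|\le2}w_e(x)\prod_{e\in\E}\big(w_e(x)-1\big).
\end{equation}
Here $\E$ ranges over the constantly many hypergraphs on $[k]$ whose edges have size at least 3. After scaling by $Z^{s'}$, every factor is an integer that can be computed in time $(sf)^{O(1)}$.

Fix $\E$. Call $x$ \emph{admissible} if $I_e(x)>0$ for all $e\in\E$. Only admissible tuples contribute to $\Sigma_\E$.

Let $B,Q\subseteq[k]$ be disjoint. We say that $B$ is \emph{$h$-attached} to $Q$ if it can be partitioned into $D_1,\dots,D_r$ such that, for every $i$, we have $|D_i|\ge h-1$ and some edge of $\E$ contains both $D_i$ and a position from $Q\cup D_1\cup\dots\cup D_{i-1}$. A nonempty set $B$ is an \emph{$h$-bundle} if $B\setminus\{i\}$ is $h$-attached to $\{i\}$ for every $i\in B$. Singletons are $h$-bundles, and every $(h+1)$-bundle is an $h$-bundle.

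\begin{lemma}\label{lem:bundle}
\begin{enumerate}[label=(\roman*)]
\item Let $B$ be $h$-attached to $Q$. Given $x_Q$, we can list at most $(N'_h)^{|B|}$ distinct tuples that include $x_B$ for every admissible $x$ extending $x_Q$. The time is $(N'_h)^{|B|}(sf)^{O(1)}$.
\item If an edge meets $h$ disjoint $h$-bundles, then their union is an $h$-bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Process $D_1,D_2,\dots$ in order. The sets at the positions in $D_i$ share an element with a set that is already chosen. There are at most $s'$ choices for this element, and then at most $f^{|D_i|}$ choices for the sets. We have $s'f^{|D_i|}\le(f(s')^{1/(h-1)})^{|D_i|}$. Finally, remove duplicates. If $N_h'=n'$, list all tuples instead.

(ii) Let the edge meet the bundles $B_1,\dots,B_h$ in $i_1,\dots,i_h$, and say that we start from a position of $B_1$. Attach the rest of $B_1$. Then attach $\{i_2,\dots,i_h\}$ through $i_1$. Then attach the rest of each $B_j$ to $i_j$.
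\end{proof}

The next lemma takes the place of the arity-reducing hypercuts of~\cite{FKR26}.

\begin{lemma}[Decomposition]\label{lem:dec}
For every $h\ge2$ there is a partition $[k]=Q\cup G\cup U$, together with partitions of $G$ and of $U$ into \emph{cells} of size less than $\sqrt k$, such that:
\begin{enumerate}[label=(\roman*)]
\item $Q$ is a disjoint union of at most $5\sqrt k$ many $(h+1)$-bundles;
\item every edge of $\E$ meets at most $h$ cells;
\item an edge of $\E$ that meets two cells of $U$ meets no other cell;
\item every cell of $G$ is $3$-attached to $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Atoms.} Start with the partition of $[k]$ into singletons. While some edge meets $h+1$ parts of size less than $\sqrt k$, merge these parts. By Lemma~\ref{lem:bundle}(ii), all parts are $(h+1)$-bundles. Put the at most $\sqrt k$ parts of size at least $\sqrt k$ into $Q$, and call the other parts \emph{atoms}. Every edge meets at most $h$ atoms.

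\emph{Trees.} We arrange the atoms into rooted trees, one tree at a time. The root is any unused atom. While some edge meets a node of the current tree and two unused atoms, these two atoms together form a new child of that node. When no such edge exists, we start the next tree. No edge meets three trees, since otherwise the earliest of them could have grown further.

\emph{Cells.} In a copy of this forest, repeatedly take a lowest node whose remaining subtree contains at least $\sqrt k$ positions, mark it, and delete that subtree. This marks at most $\sqrt k$ nodes. Also mark the root of every tree that contains a marked node. Add the atoms of all marked nodes to $Q$. There are at most $4\sqrt k$ of them, which proves (i).

The cells are the components of the original forest after removing the marked nodes. By the choice of lowest nodes, each has fewer than $\sqrt k$ positions. The trees without marks are the cells of $U$, and the other cells form $G$. Property (ii) holds because cells are unions of atoms. Property (iii) holds because no edge meets three trees.

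For (iv), note that the top node of a cell of $G$ has a marked parent. Go through the nodes of the cell from the top down. For each node, the edge that created it contains a position of its parent and one position from each of its two atoms. Attach these two positions first. Then attach the rest of both atoms, which are $3$-bundles.
\end{proof}

\subsection{Combining the Algorithms}

An instance may have large parts of both kinds $G$ and $U$. The following lemma handles every such mixture.

\begin{lemma}\label{lem:mix}
Consider a sum-product of arity $3$ whose variables are split into classes $G$ and $U$ of masses $m_G$ and $m_U$. Suppose that a factor which involves two variables of $U$ involves no other variable. Then its value can be computed in time $O^*(2^{0.975m_G+0.7484m_U+O(\beta)})$.
\end{lemma}

\begin{proof}
If $m_G=0$, use Theorem~\ref{thm:sp}(i). Otherwise let $r=m_U/m_G$. In each of the following cases we give the exponent divided by $m_G$, and we show that it is at most $0.975+0.7484r$.
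\begin{itemize}
\item $r\le0.105$. Theorem~\ref{thm:sp}(ii) gives $0.9525(1+r)$. This suffices for all $r\le0.11$.
\item $0.105\le r\le2$. Split $U$ into two halves. No factor meets both halves and $G$, so a matrix product of shape $(m_U/2,m_G,m_U/2)$ gives the value. By \eqref{eq:mm1} the exponent is $1+r/2+r^2/16$. This is convex in $r$. At $r=0.105$ we have $1.0532<1.0535$, and at $r=2$ we have $2.25<2.47$.
\item $2\le r\le130$. Form three equal blocks, one of which contains $G$. Again no factor meets all three, and one matrix product gives $0.75(1+r)$. This suffices for all $r\le140$.
\item $r\ge130$. Enumerate the assignments of $G$ and apply Theorem~\ref{thm:sp}(i) to $U$. This gives $1+0.7482r$, which suffices for all $r\ge125$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Take a regularized instance and a term $\Sigma_\E$ of \eqref{eq:mayer}. Apply Lemma~\ref{lem:dec}, with $h=3$ in case (a). Enumerate $x_Q$ by guessing one set in each bundle and using Lemma~\ref{lem:bundle}(i). There are at most $(n')^{5\sqrt k}(N'_{h+1})^{|Q|}$ choices.

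For each choice, regard every cell $B$ as one variable. If $B\subseteq U$, its domain is $[n']^{B}$. If $B\subseteq G$, its domain is the list of at most $(N_3')^{|B|}$ tuples from Lemma~\ref{lem:bundle}(i). No admissible tuple is lost or repeated, so the values of these sum-products add up to $\Sigma_\E$. Each has arity $h$ and satisfies $2^\beta=O((n')^{\sqrt k})$.

In case (a), Lemma~\ref{lem:dec}(iii) lets us apply Lemma~\ref{lem:mix}. As $n'=O(sf)$, the total time is
\[
(N_4')^{|Q|}\,(N_3')^{0.975|G|}\,(n')^{0.7484|U|}\,(sf)^{O(\sqrt k)}
=O\Big(\max\{N_4,N_3^{0.975},N_2^{0.7484}\}^k\Big)\cdot(sf)^{O(\sqrt k)}.
\]
In case (b), we use Theorem~\ref{thm:sp}(iii) and $N_3'\le n'$. The time is $(N'_{h+1})^{|Q|}(n')^{(1-\eps_h)(k-|Q|)}(sf)^{O_h(\sqrt k)}$, which is within the claimed bound.

Finally, Lemma~\ref{lem:reg} creates $O(f^j)$ instances whose budget is reduced by $j$. This does not affect either bound, since $f\le N_{h+1}$.
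\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:pds})]
Here $s,f\le t$, so the input has size $O(nt)$ and $N_h\le t^{h/(h-1)}$. The base in Theorem~\ref{thm:main}(a) is at most $t^{1.4968}+t^{1.4625}+t^{4/3}$, and $1.4968k+O(\sqrt k)\le1.497k+O(1)$.

If $t\le n^{1-\delta}$, let $h=\lceil2/\delta\rceil$. Then $N_{h+1}\le t^{1+1/h}\le n^{1-\delta/2}\le n^{1-\eps_h}$. So Theorem~\ref{thm:main}(b) gives the second claim with $\eps=\eps_h/2$.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:all})]
Each $N_h$ is a fixed positive power of $n$. If $N_4<n$, then $N_4$ is polynomially smaller than $N_3$. So all three terms in Theorem~\ref{thm:main}(a) are polynomially smaller than $N_2^{3/4}+N_3$. Otherwise $N_3=n$, and we apply Theorem~\ref{thm:main}(b) with an $h$ such that $\varphi+\sigma/h<1$. For large $k$, the savings outweigh the lower-order factors and the input size.
\end{proof}

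\section{Sum-Products via Folding}\label{sec:fold}

This section proves Theorem~\ref{thm:sp}. We first set up the folding identity, and then treat the three parts in order.

\subsection{Folding along a Code}

Let $|g|$ be the Hamming weight of $g\in\F_2^L$, and let $\kappa(\lambda)=1-\log(1+2^{-\lambda})$. We will use
\[
\kappa(1)>0.415,\qquad\kappa(\tfrac58)>0.2789,\qquad\kappa(\tfrac12)>0.2284 .
\]
The following lemma is a standard Gilbert--Varshamov argument over a small ensemble of codes.

\begin{lemma}\label{lem:code}
Given integers $1\le\rho\le L$, we can find in time $2^{L+\rho}L^{O(1)}$ a subspace $C\subseteq\F_2^L$ of dimension $\rho$ such that
\[
\sum_{g\in C\setminus\{0\}}2^{-\lambda|g|}\le4\cdot2^{\rho-\kappa(\lambda)L}\qquad\text{for all }\lambda\in\{\tfrac12,\tfrac58,1\}.
\]
\end{lemma}

\begin{proof}
Identify $\F_2^L$ with the field of order $2^L$, and fix a subspace $V$ of dimension $\rho$. Let $C=\alpha V$ for a uniformly random $\alpha\ne0$. Each nonzero word lies in $C$ with probability $\frac{2^\rho-1}{2^L-1}\le2^{\rho-L}$. So the expected sum is at most $2^{\rho-L}(1+2^{-\lambda})^L=2^{\rho-\kappa(\lambda)L}$. By Markov's inequality some $\alpha$ works for all three values of $\lambda$, and we try every $\alpha$.
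\end{proof}

For $y=(y^0,y^1)\in\{0,1\}^L\times\{0,1\}^L$, let $gy$ be obtained by exchanging $y^0_i$ and $y^1_i$ for all $i\in\supp(g)$. This defines an action of $C$, in which $g$ fixes a $2^{-|g|}$ fraction of all pairs. If $\rho\le0.415L$, then by Burnside's lemma and Lemma~\ref{lem:code} there are at most $5\cdot2^{2L-\rho}$ orbits. We list a representative $y_O$ of every orbit $O$ in time $2^{2L}L^{O(1)}$. For a function $F$ of $y$, put $\widehat F(y)=\sum_{g\in C}F(gy)$.

\begin{lemma}[Folding]\label{lem:fold}
For all functions $F,F'$,
\[
\sum_yF(y)F'(y)=\sum_O\frac{|O|}{|C|}\,\widehat F(y_O)\,\widehat{F'}(y_O)\ -\sum_{g\in C\setminus\{0\}}\ \sum_yF(gy)F'(y).
\]
\end{lemma}

\begin{proof}
We have $F(y)=\widehat F(y)-\sum_{g\ne0}F(gy)$. The function $\widehat F$ is constant on each orbit $O$, and $\sum_{y\in O}F'(y)=\frac{|O|}{|C|}\widehat{F'}(y_O)$.
\end{proof}

We call the sum over orbits the \emph{folded term}, and the inner sum for each $g\ne0$ a \emph{twisted term}. To stay within the integers, we divide by $|C|$ only at the end. Twisted terms are useful for the following reason:
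\begin{equation}\label{eq:free}
\text{neither $(gy)^0$ nor $y^1$ depends on the $|g|$ bits $y^0_i$ with $i\in\supp(g)$.}
\end{equation}
We call these bits \emph{free}. In the next two proofs, finding the code and listing the orbits is never the bottleneck, and we omit the terms $O(\beta)$ from exponents.

\subsection{Arity Two}

\begin{proof}[Proof (of Theorem~\ref{thm:sp}(i))]
Form a block $p$ of $0.33m$ bits, blocks $a,c$ of $0.305m$ bits each, and blocks $y^0,y^1$ of $L=0.03m$ bits each. Let $\rho=0.0078m$. Group the factors into three products:
\begin{itemize}
\item $F_0(a,c)$ contains the factors joining $a$ to $c$;\item $F(a,p,y)$ contains all other factors that involve $a$, and the factors joining $p$ to $y^0$;
\item $F'(c,p,y)$ contains the remaining factors, including those joining $p$ to $y^1$.
\end{itemize}
Apply Lemma~\ref{lem:fold} for every fixed $a,c,p$.

\emph{The folded term} is
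\[
\sum_{a,c}F_0(a,c)\sum_{p,O}\frac{|O|}{|C|}\,\widehat F(a,p,y_O)\,\widehat{F'}(c,p,y_O).
\]
We tabulate $\widehat F$ and $\widehat{F'}$ directly in time $O^*(2^{0.695m})$. The inner sums form a matrix product of shape $(0.305m,\ 0.3822m,\ 0.305m)$. By \eqref{eq:mm1} its exponent is at most
\[
\Big(0.305+0.3822+\frac{0.305^2}{4\cdot0.3822}\Big)m<0.7481m .
\]

\emph{Twisted terms.} Fix $g\ne0$, and let $y^\circ$ consist of the bits of $y$ that are not free. By \eqref{eq:free}, a factor that involves $p$ depends only on $p$ and either $y^\circ$ or at most one variable of $a\cup c$. Together, $y^\circ$, $a$ and $c$ have $W=0.67m-|g|$ bits. Since $y^\circ$ has at most $0.06m$ bits, we can split these into two sides of $W/2+O(\beta)$ bits each, keeping $y^\circ$ on one side and splitting no variable of $a\cup c$.

No factor that involves $p$ meets both sides. So one matrix product of shape $(W/2,\ 0.33m,\ W/2)$ sums the product of these factors over $p$, for all $(a,c,y^\circ)$. We then enumerate $(a,c,y)$ and multiply by the other factors, in time $O^*(2^{0.67m})$. By \eqref{eq:mm4}, the exponent for this term is at most
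\[
\max\{0.7525m-|g|,\ \ 0.74875m-\tfrac58|g|,\ \ 0.67m\}.
\]
Summing the running times over all $g\ne0$ with Lemma~\ref{lem:code} gives exponent at most
\[
\rho+\max\{0.7525m-0.415L,\ \ 0.74875m-0.2789L,\ \ 0.67m\}=0.748183m .\qedhere
\]
\end{proof}

\subsection{Arity Three}

Here we group the factors as Fischer does~\cite{Fis26}, but we replace his recursion by a single fold.

\begin{proof}[Proof (of Theorem~\ref{thm:sp}(ii))]
Form two blocks $x,w$ of $\xi=0.175m$ bits each and two blocks of $0.325m$ bits each. Write the latter as $(p,y^0)$ and $(q,y^1)$, where $p,q$ have $0.095m$ bits and $y^0,y^1$ have $L=0.23m$ bits. Let $\rho=0.0475m$.

Every factor misses one of the four blocks. So the product of all factors can be written as $F_1F_2F_3F_4$, where $F_1$ ignores $w$, $F_2$ ignores $(q,y^1)$, $F_3$ ignores $(p,y^0)$, and $F_4$ ignores $x$. Apply Lemma~\ref{lem:fold} to $F=F_1F_2$ and $F'=F_3F_4$, for every fixed $x,w,p,q$.

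\emph{The folded term} has $O(2^{m-\rho})$ summands. For fixed $x,p,O$, the values of $\widehat F$ for all $(q,w)$ form a matrix product of shape $(2\rho,\rho,\xi)$, whose inner index is $g\in C$. Likewise, for fixed $w,q,O$, the values of $\widehat{F'}$ for all $(p,x)$ form a product of the same shape. By \eqref{eq:mm2}, these products take time almost linear in their output size. So the exponent is $m-\rho=0.9525m$.

\emph{Twisted terms.} Fix $g\ne0$. By \eqref{eq:free}, the free bits now occur only in $F_1$ and $F_4$. Enumerate all bits other than $x$, $w$ and the free bits. A product of shape $(\xi,|g|,\xi)$ sums $F_1F_4$ over the free bits, for all $(x,w)$. We multiply the results by $F_2F_3$ and add them up. By \eqref{eq:mm3}, the exponent is at most
\[
m-2\xi-|g|+\omega(\xi,|g|,\xi)\ \le\ m-\min\{|g|,\ \tfrac14\xi+\tfrac12|g|,\ \tfrac34\xi\}.
\]
Summing over $g\neq0$ with Lemma~\ref{lem:code} gives exponent at most
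\[
m+\rho-\min\{0.415L,\ \tfrac14\xi+0.2284L,\ \tfrac34\xi\}=0.95205m .\qedhere
\]
\end{proof}

\subsection{Arbitrary Arity}

For large arity we need a problem that reproduces itself under both folding and twisting. Let $z$ range over $\{0,1\}^\mu$, and let $a,b$ range over $\{0,1\}^\ell$. In the \emph{transfer problem} we are given a table $v(z,a)$ and functions $F_1,\dots,F_j$ that can be evaluated in time $\tau$. We must compute the table
\[
o(z,b)=\sum_av(z,a)\prod_{i=1}^jF_i(z,a,b).
\]
We call $z$ the \emph{shared} index, $a$ the \emph{input} index and $b$ the \emph{output} index. The instance has \emph{gap} $\Lambda$ if we are given disjoint sets $B_1,\dots,B_j$ of at least $\Lambda$ bit positions of $z$ such that $F_i$ ignores $B_i$.

Direct evaluation takes time $O^*(2^{\mu+2\ell})$. With a large gap, we can come close to the size $2^{\mu+\ell}$ of the tables. For integers $d\ge0$ and $P\ge1$, let
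\[
K(d,P)=18^d\,2^{d(d+1)}P^{d+1},\qquad\text{so that}\qquad K(d,P)=18P\cdot K(d-1,4P)\ \text{ for } d\ge1.
\]

\begin{lemma}[Transfer]\label{lem:transfer}
Let $d,P$ be constants, let $j=2^d$, and let $\ell$ be a positive multiple of $K(d,P)$. A transfer problem with $j$ functions and gap $K(d,P)\,\ell$ can be solved in time $O^*(2^{\mu+\ell+\ell/P})$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$, enumerate all bits of $z$ except for $P\ell$ bits of $B_1$. What remains is a matrix product of shape $(P\ell,\ell,\ell)$. By \eqref{eq:mm1}, its exponent is at most $P\ell+\ell+\ell/(4P)$.

Now let $d\ge1$, and put
\[
j'=j/2,\qquad K'=K(d-1,4P),\qquad D=2P,\qquad\rho=\ell/D,\qquad L=8K'\ell .
\]
Note that $K(d-1,P)$ divides $K'$, and that $K'$ divides $\rho$. Take $C$ from Lemma~\ref{lem:code}. Since $\rho\le L/16$ and $L\geq 20$, the bound for $\lambda=1$ shows that every nonzero $g\in C$ satisfies
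\[
|g|\ge0.415L-\rho-2\ge L/4=2K'\ell .
\]

\emph{The group action.} We have $|B_i|\ge18PK'\ell\ge DL+K'\ell$. So we can choose in each $B_i$ disjoint \emph{segments} $B_i^1,\dots,B_i^D$ of length $L$ and a \emph{reserve} $R_i$ of length $K'\ell$. For $e\in[D]$ and $g\in C$, let $g_e$ act on $z$ by exchanging the bits of $B_i^e$ and $B_{i+j'}^e$ at the positions in $\supp(g)$, simultaneously for all $i\le j'$. These maps commute.

Let $\Gamma_e\cong C^e$ be the group generated by the maps with index at most $e$, with $\Gamma_0$ trivial. It moves only the segments with index at most $e$. Applying Burnside's lemma to each index as before, $\Gamma_e$ has at most $5^e2^{\mu-e\rho}$ orbits on $\{0,1\}^\mu$. We encode a representative $\bar z$ by the number of its orbit on the moved segments, followed by all its other bits. This takes $\mu-e\rho+O(1)$ bits; unused numbers stand for an arbitrary representative. Every $z$ equals $\gamma'\bar z$ for some $\bar z$ and some $\gamma'\in\Gamma_e$. The code and the representatives can be found in time $O^*(2^\mu)$.

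\emph{The identity.} Suppressing the arguments $a,b$, let
\[
U=v\prod_{i\le j'}F_i,\qquad V=\prod_{i>j'}F_i,\qquad U_e(z)=\sum_{\gamma\in\Gamma_e}U(\gamma z).
\]
Then $U_0=U$ and $U_e(z)=U_{e-1}(z)+\sum_{g\ne0}U_{e-1}(g_ez)$. Telescoping gives
\begin{equation}\label{eq:tele}
o(z,b)=\sum_aU_D(z)V(z)\ -\ \sum_{e=1}^D\ \sum_{g\in C\setminus\{0\}}\ \sum_aU_{e-1}(g_ez)V(z).
\end{equation}

\emph{The folded term.} Let $\bar z$ range over the representatives for $\Gamma_D$, which has $2^\ell$ elements. First compute
\[
U_D(\bar z,a,b)=\sum_{\gamma\in\Gamma_D}v(\gamma\bar z,a)\prod_{i\le j'}F_i(\gamma\bar z,a,b).
\]
This is a transfer problem with shared index $(\bar z,a)$, input index $\gamma$ and output index $b$. Since $U_D$ is invariant under $\Gamma_D$, the first sum in \eqref{eq:tele} at $z=\gamma'\bar z$ equals
\[
\sum_aU_D(\bar z,a,b)\prod_{i>j'}F_i(\gamma'\bar z,a,b).
\]
This is a transfer problem with shared index $(\bar z,b)$, input index $a$ and output index $\gamma'$.

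Both problems have $j'$ functions, $\mu+O(1)$ shared bits, and input and output indices of $\ell$ bits. The reserves give both of them gap $K'\ell\ge K(d-1,P)\,\ell$. By induction they take time $O^*(2^{\mu+\ell+\ell/P})$.

\emph{Twisted terms.} Fix $e$ and $g\ne0$, and let $\bar z$ range over the representatives for $\Gamma_{e-1}$. At $z=\gamma'\bar z$, the corresponding term of \eqref{eq:tele} equals
\[
\sum_{a}\ \sum_{\gamma\in\Gamma_{e-1}}v(g_e\gamma\bar z,a)\prod_{i\le j'}F_i',
\qquad\text{where}\quad F_i'=F_i(g_e\gamma\bar z,a,b)\cdot F_{i+j'}(\gamma'\bar z,a,b).
\]
This is a transfer problem with the $j'$ functions $F_i'$, shared index $\bar z$, input index $(a,\gamma)$ and output index $(b,\gamma')$. The last two indices have $\ell'=\ell+(e-1)\rho\le2\ell$ bits each, and $K'$ divides $\ell'$. The shared index has $\mu'=\mu-(e-1)\rho+O(1)$ bits.

Consider the bits of $B^e_{i+j'}$ at the positions in $\supp(g)$. They appear unchanged in the encoding of $\bar z$, and neither $\gamma$ nor $\gamma'$ moves them. The function $F_{i+j'}$ ignores them. The map $g_e$ sends them into $B_i^e$, where $F_i$ ignores them. So $F_i'$ ignores them, and the instance has gap $|g|\ge2K'\ell\ge K'\ell'$.

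We apply the induction hypothesis with $4P$ in place of $P$. The exponent for this term is
\[
\mu'+\ell'+\frac{\ell'}{4P}\ \le\ \mu+\ell+\frac{\ell}{2P}+O(1).
\]
There are fewer than $D\,2^\rho=D\,2^{\ell/(2P)}$ twisted terms, so together they take time $O^*(2^{\mu+\ell+\ell/P})$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:sp}(iii))]
Let $d=\lceil\log h\rceil$, $j=2^d$ and $K=K(d,2)=2^{O(\log^2h)}$. After increasing $m$ by $O_h(\beta)$, we have $m=(jK+2)\ell$ for a multiple $\ell$ of $K$. Form blocks $a,b$ of $\ell$ bits each and blocks $B_1,\dots,B_j$ of $K\ell$ bits each, and let $z=(B_1,\dots,B_j)$.

A factor that involves $a$ has at most $h-1<j$ other variables, so it misses some $B_i$. Assign it to such an $i$, and let $F_i$ be the product of the factors assigned to $i$. Lemma~\ref{lem:transfer}, with $v=1$ and $P=2$, computes $\sum_a\prod_iF_i$ for all $(z,b)$ in time $O^*(2^{jK\ell+3\ell/2})=O^*(2^{m-\ell/2})$. It remains to multiply by the factors that do not involve $a$ and to sum over $(z,b)$, which takes time $O^*(2^{m-\ell})$. This proves the claim with $\eps_h=1/(2jK+4)$.
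\end{proof}

\begin{thebibliography}{9}

\bibitem{ALPPW26}
J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams.
Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem{CIMY26}
T.~M.~Chan, R.~Itakura, Z.~Ma, and Y.~Yu.
The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.

\bibitem{EG04}
F.~Eisenbrand and F.~Grandoni.
On the complexity of fixed parameter clique and dominating set. \emph{Theoretical Computer Science} 326(1--3):57--67, 2004.

\bibitem{Fis26}
N.~Fischer.
The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem{FKR26}
N.~Fischer, M.~K\"unnemann, and M.~Redzic.
Conditionally tight algorithms for maximum $k$-coverage and partial $k$-dominating set via arity-reducing hypercuts. arXiv:2601.16923, 2026.

\bibitem{JMN26}
A.~Jabal Ameli, N.~Mohrin, and J.~Nederlof.
Counting 6-cliques in $O(n^{5.97})$ time and $O(\log n)$ space. arXiv:2611.24750, 2026.

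\bibitem{NP85}
J.~Ne\v{s}et\v{r}il and S.~Poljak.
On the complexity of the subgraph problem. \emph{Commentationes Mathematicae Universitatis Carolinae} 26(2):415--419, 1985.

\bibitem{OAI26}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem{Uzn26}
P.~Uzna\'nski.
Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\end{thebibliography}

\end{document}
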